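\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Oh}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title{DUALITY OF DISCREPANCIES\\
and termination of flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newtheorem{warning}{Warning}

\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{monot}{Monotonicity}
\newtheorem*{smoothing}{Smoothing}
\newtheorem*{duality}{Duality}
\newtheorem*{specialization}{Specialization}
\newtheorem*{theorem}{Theorem}

\begin{document}

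\maketitle

The main cases in which an arbitrary sequence of flips is known to
terminate are:
\begin{description}
\item{(1)} $3$-folds, by Shokurov's difficulty \cite{Sh85} \cite{Sh96};
\item{(2)} terminal and canonical $4$-folds, where a count of cycles
is added \cite[Theorem~5-1-15]{KMM} \cite{Fu} (see also \cite{AHK}),
and recently log canonical $4$-folds \cite{OAI};
\item{(3)} klt pairs with a big boundary \cite{Ha}, for which the
Cartier index stays bounded \cite{HQZ};
\item{(4)} several classes of $5$-folds \cite{HLZ}
\cite{Tr};\footnote{Recent work of J.~Liu on termination for $5$-folds
is mentioned in \cite{Tr}. We have not seen it, and we claim no new
termination result in dimension $\le5$.} and
\item{(5)} sequences starting from a nonsingular, or Gorenstein
terminal, variety of dimension $\le 6$ \cite{Ji}.
\end{description}
In any dimension, Shokurov \cite{Sh04} derived termination from two
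conjectures on the m.l.d. (minimal log discrepancy): lower
semicontinuity and the ascending chain condition. A proof of the first
has just appeared \cite{La}. The second is open.

In \cite{Sh02} an $n$-dimensional flip is measured by the m.l.d. $a$
in its exceptional locus, and the inequalities predicted there give
$a\le(n+1)/2$. We prove that, {\em in every dimension, flips with
$a\ge (n-3)/2$ terminate\/}, with no use of the ascending chain
condition. In particular, {\em every sequence of flips starting from a
nonsingular projective $7$-fold terminates\/}. The reason is a local
theorem, called Duality below: {\em each fractional log discrepancy of
a klt $n$-fold is congruent modulo $\Z$ to one of two log
discrepancies whose sum is an integer $\le n$\/}. It extends to all
klt singularities Kawamata's theorem on terminal $3$-fold points
\cite{Ka}, and it bounds the Cartier index along a sequence of flips.

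We fall short of termination in general: the boundary is $0$
throughout, and even for terminal $6$-folds one case remains
(Corollary~\ref{six}). The only recent result used in the proofs is
the following theorem from a preprint of Z.~Xu
\cite[Theorem~1.1]{Xu}:
\begin{description}
\item{\rm (FRC)} the nonsingular locus of a klt Fano variety contains
a {\em free\/} rational curve, that is, a nonconstant map from
$\mathbb P^1$ which pulls the tangent bundle back to a nef bundle.
\end{description}
Notation is collected at the end.

\begin{definition}
The base field is $\C$, and $X$ is a klt variety of dimension
$n\ge2$. A {\em valuation\/} is $v=q\ord_P$, where $q$ is a positive
integer and $P$ is a prime divisor over $X$. Its log discrepancy
$a(v)=a(X,v)$ is $q$ times the log discrepancy $a(P)$ of $P$. For a
nonempty closed $F\subsetneq X$, the m.l.d. {\em in\/} $F$ is the least
$a(v)$ for $v$ with center in $F$. For numbers, $\equiv$ denotes
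congruence modulo $\Z$.

A {\em flip\/} is a diagram $X\to Z\gets X^+$ of small birational
contractions of normal projective varieties, not isomorphisms, with
$-K_X$ and $K_{X^+}$ ample over $Z$. If $E$ and $E^+$ are the
exceptional loci, then $X\setminus E\cong X^+\setminus E^+$. The flip
{\em moves\/} $v$ if the center of $v$ on $X$ lies in $E$ or,
equivalently, its center on $X^+$ lies in $E^+$.
\end{definition}

\begin{monot}[{\cite[Lemma~3.38]{KM}}]
We have $a(X^+,v)\ge a(X,v)$, with $>$ exactly when the flip moves $v$.
\end{monot}

We treat each residue class of log discrepancies separately. For
$\theta\in\Q$ and an irreducible closed $V\subsetneq X$, let
$a^\theta(V)$ be the least $a(v)\equiv\theta$ for $v$ with center
{\em equal to\/} $V$. It is $+\infty$ when there is no such $v$.

\begin{lemma}[cf. \cite{Am}]\label{std}
\begin{enumerate}
\item If $a$ is the m.l.d. in $F$, then only finitely many valuations
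with center in $F$ have $a(v)<a+1$.
\item The function $a^\theta(x)$ of a closed point $x$ is
constructible, and $a^\theta(x)=a^\theta(V)+\dim V$ for general
$x\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi:Y\to X$ be a resolution, and $D=\sum D_j$ a simple normal
crossing divisor containing the exceptional divisors. If $v$ has
center $T$ on $Y$ and $J=\{j\mid T\subseteq D_j\}$, then
\begin{equation}\label{retr}
a(v)=\sum_{j\in J}v(D_j)a(D_j)+e,\qquad e\in\Z,\quad e\ge\codim T-|J|,
\end{equation}
where $e$ is the log discrepancy for $(Y,D)$. For any $T\ne Y$ and any
positive integers $v(D_j)$, $j\in J$, the lower bound for $e$ is attained by the
monomial valuation with weight $1$ on the remaining parameters of $T$.

(1) Choose $\pi^{-1}F$ to be a union of some $D_j$. The sum in
(\ref{retr}) is $\ge a$, so $e=0$. Thus $v$ is monomial along a stratum
of $D$, with bounded weights.

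(2) Let $D_J^\circ$ be the open stratum given by $J$, and let $c_J$ be
the least sum $\sum_{j\in J}m_ja(D_j)\equiv\theta$ with integers
$m_j\ge1$. For general $x\in V$, we obtain
$$
a^\theta(V)+\dim V=
\min_J\bigl\{c_J+n-|J|-\dim(\pi^{-1}x\cap D_J^\circ)\bigr\},
$$
where only nonempty intersections are counted. For $V=x$ this holds
at every closed point. Both assertions follow.
\end{proof}

Valuations with small log discrepancy will be found by counting
parameters of holomorphic curves in $X$. Related counts are made with
jets in \cite{EMY} and with orbifold rational curves in \cite{LZ}. Our
finite dimensional parameter spaces are in the spirit of \cite{Dr}.

Fix a valuation $v=q\ord_P$ and a closed point $x$ of its center. After
shrinking $X$ around $x$ we have the following data.
\begin{description}
\item{\rm (LOC)} $X$ is affine and $rK_X$ is generated by a form
$\omega$. The map $p:X\to\C^n$ is finite and surjective, and \'etale
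over $\{\delta\ne0\}$, for a reduced polynomial $\delta$ which vanishes
on the image of the center of $v$. We also write $\delta$ for its
pullbacks. The projective resolution $\pi:Y\to X$ is an isomorphism
over $\{\delta\ne0\}$, and the zeros of $\delta$ on $Y$ form a simple
normal crossing divisor $D=\sum D_j$. One of the $D_j$ is $P$, and
$\pi^{-1}x$ is a union of some $D_j$.
\end{description}
Write $p^*(dz_1\wedge\dots\wedge dz_n)^r=h\omega$. The function $h$ is
regular, and vanishes only where $\delta$ does.

A {\em branch\/} is a holomorphic germ $\gamma:(\C,t_0)\to X$ on which
$\delta$ is not identically zero. It lifts to $Y$, with contact orders
$m_j$ along the $D_j$. Put
$$
a(\gamma)=\sum m_ja(D_j),\qquad \rho(\gamma)=\tfrac1r\ord_{t_0}h\gamma.
$$
Unless all $m_j=0$, the number $a(\gamma)$ is the log discrepancy of a
monomial valuation with weights $m_j$. Let
$L(\gamma)\subseteq\Oh_{\C,t_0}^n$ be the image of
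$\gamma^*T_Y(-\log D)$ under the differential of $p\pi$. As a section
of $K_Y+D$, the form $dz_1\wedge\dots\wedge dz_n$ has the integral order
$\alpha_j=a(D_j)+\frac1r\ord_{D_j}h$ along $D_j$. So, with
$\alpha=\max\alpha_j$,
\begin{equation}\label{col}
\dim\Oh_{\C,t_0}^n/L(\gamma)=a(\gamma)+\rho(\gamma)
\le\alpha\ord_{t_0}\delta\gamma.
\end{equation}
In particular, $a(\gamma)\equiv-\rho(\gamma)$.

\begin{lemma}\label{tan}
Let $\gamma_\tau$ be a holomorphic family of maps from a disc to $X$,
parametrized by a manifold $T$, such that each $\delta\gamma_\tau$
vanishes only at $t=0$. For $\tau$ in a dense open subset of $T$, all
first derivatives of $p\gamma_\tau$ with respect to $\tau$ lie in
$L(\gamma_\tau)$.
\end{lemma}

\begin{proof}
The family lifts to $Y$ outside a subset of codimension $\ge2$
contained in $T\times0$. Near the other points of $T\times 0$, an
equation of $D_j$ pulls back to a unit times a power of $t$. Hence the
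derivatives in $\tau$ are sections of $\gamma_\tau^*T_Y(-\log D)$.
\end{proof}

\begin{definition}
A zero $t_0$ of $\delta\gamma$ is {\em ordinary\/} if the branch at
$t_0$ has $\rho=\ord_{t_0}\delta\gamma-1$. For instance, this holds
when $\gamma$ crosses a component of $\{\delta=0\}\subset X$
transversely at a general point, because $\delta$ is reduced on $\C^n$.
A branch is {\em smoothable\/} if, on a small disc, it is a uniform
limit of holomorphic maps to the nonsingular locus $X_\reg$.
\end{definition}

\begin{lemma}\label{glue}
\begin{enumerate}
\item Let $\Omega\subset\C$ be a closed disc or annulus, and
$\gamma:\Omega\to X$ a holomorphic map such that $\delta\gamma$ has $d$
zeros, counted with multiplicity, and none on the boundary. If all
branches of $\gamma$ are smoothable, then $\gamma$ is a uniform limit
of maps $\gamma^\nu:\Omega\to X_\reg$ with only ordinary zeros, such
that $p\gamma^\nu-p\gamma$ is a polynomial of degree $<d$.

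One point $t_0$ can be exempted, in both the hypothesis and the
conclusion. Then, for any given $m\ge d$, the polynomial can be taken of
degree $<d+m$ and divisible by $(t-t_0)^m$, and the orders of $\delta$
and $h$ at $t_0$ are unchanged.
\item A branch which is a uniform limit of discs with only smoothable
branches is smoothable.
\item A branch which agrees to arbitrarily high order with smoothable
branches is smoothable.
\end{enumerate}
\end{lemma}

\begin{proof}
On bounded sets,
$\delta(z+\delta(z)\varepsilon)=\delta(z)(1+O(|\varepsilon|))$ for
$\varepsilon\in\C^n$. So, for $\xi$ in a bounded open subset of $X$ with
$\delta(\xi)\ne0$ and for small $\varepsilon$, path lifting defines a
holomorphic map $\Phi(\xi,\varepsilon)\in X$ with
$$
p\Phi(\xi,\varepsilon)=p(\xi)+\delta(\xi)\varepsilon,\qquad
\Phi(\xi,0)=\xi.
$$
It is bounded, hence it extends over $\delta(\xi)=0$ by normality. There
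$\Phi(\xi,\varepsilon)=\xi$, since $p$ has finite fibres. Thus $\Phi$
preserves $X_\reg$. If a curve $\beta(t)$ is replaced by
$\Phi(\beta(t),\varepsilon(t))$, the zeros of $\delta$ stay in place.
The orders of $\delta$ and $h$ at them are unchanged, by Rouch\'e's
theorem applied to the homotopy $\lambda\varepsilon(t)$,
$0\le\lambda\le1$.

(1) Take small disjoint discs $\Delta_i$ around the zeros of
$\delta\gamma$, and any holomorphic $\gamma_i^\nu\to\gamma$ on
$\Delta_i$. These can be patched as follows. Let $f_i^\nu$ be the monic
polynomial with the same zeros as $\delta\gamma_i^\nu$. Let $g^\nu$ be
the polynomial map of degree $<d$ which is congruent to
$p\gamma_i^\nu-p\gamma$ modulo $f_i^\nu$ for every $i$. The limits of the
$f_i^\nu$ are pairwise coprime, so $g^\nu\to0$. The functions
$$
\varepsilon_i^\nu=(p\gamma+g^\nu-p\gamma_i^\nu)/\delta\gamma_i^\nu
$$
are holomorphic, and tend to $0$ by the maximum principle. Put
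$\gamma^\nu=\Phi(\gamma_i^\nu,\varepsilon_i^\nu)$ on $\Delta_i$, and
$\gamma^\nu=\Phi(\gamma,g^\nu/\delta\gamma)$ outside smaller discs. On
the overlaps both maps lift $p\gamma+g^\nu$ and are close to $\gamma$,
and $p$ is \'etale there. So they agree.

Patching general translates in coordinate charts, we see that a disc in
$X_\reg$ is a limit of discs in $X_\reg$ with only ordinary zeros. Hence the
$\gamma_i^\nu$ can be chosen of this kind, and patching once more gives
(1). At an exempted point take $\gamma_i^\nu=\gamma$, and use
$(t-t_0)^m$ in place of $f_i^\nu$.

(2) Apply (1) to the approximating discs.

(3) Let $\gamma'$ be smoothable and agree with $\gamma$ to high order.
Then $\varepsilon=(p\gamma-p\gamma')/\delta\gamma'$ vanishes to high
order, and $\Phi(\gamma',\varepsilon)$ is a lift of $p\gamma$ which
agrees with $\gamma$ to high order. There are finitely many lifts, so it
is $\gamma$. Now apply $\Phi(\cdot,\varepsilon)$ to the approximations
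of $\gamma'$.
\end{proof}

The next statement is where the klt property is essential. The idea of
carrying curves along a relative minimal model program comes from
\cite{Xu}.

\begin{smoothing}
Under {\rm (LOC)} there is an integer $k\ge2$ such that every branch
whose contact orders $m_j$ are all divisible by $k$ is smoothable.
\end{smoothing}

\begin{proof}
{\em Step 1: reduction to one divisor.}
Call an exceptional $D_j$ {\em $k$-removable\/} if every branch having
contact $k$ with $D_j$ at a general point is smoothable. Suppose that
each exceptional $D_j$ met by a branch is $k_j$-removable, with
$k_j\mid m_j$. In coordinates on $Y$ adapted to $D$, write the
corresponding components of the branch as $\eta_j(t)^{k_j}$. Add general
small constants to the $\eta_j$ and to the other components. The new
disc meets the exceptional locus only at general points of the $D_j$, with
contacts $k_j$. By Lemma~\ref{glue}(2) the branch is smoothable. So a
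$k$-removable divisor is removable for all multiples of $k$, and it is
enough to prove that each exceptional $D_j$ is $k$-removable for some
$k$.

{\em Step 2: reduction to a plt blow-up.}
Let $\Theta$ be the sum of the exceptional divisors. Then
$K_Y+\Theta=\pi^*K_X+A$, where $A\ge0$ has support $\Theta$. Hence a
$(K_Y+\Theta)$-MMP over $X$ is also an MMP for the klt pair
$(Y,\Theta-\varepsilon A)$. Run one with scaling. It terminates
\cite[Corollary~1.4.2]{BCHM}, and by the negativity lemma it contracts
all of $\Theta$. Its pairs are $\Q$-factorial and dlt. We use descending
induction on the order in which the divisors are contracted.

Let $Y'\to V$ be the step which contracts $S$. Let $\Theta'$ be the rest
of the boundary on $Y'$, and $\Theta_V$ its image. Choose $k$ so that the
components of $\Theta'$ are $k$-removable, and so large that
$K_{Y'}+S+(1-1/k)\Theta'$ is anti-ample over $V$. This log divisor is
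plt, and $-S$ is ample over $V$.

Shrink $V$ around a general point of the image of $S$, so that
$m\Theta_V$ is the divisor of a function $f$ for some $m>0$. Let
$\widetilde Y\to\widetilde V$ be the normalizations of $Y'$ and $V$ in
the field obtained by adjoining $f^{1/mk}$. The cover
$\widetilde V\to V$ has ramification index $k$ along $\Theta_V$ and is
\'etale elsewhere. If $\widetilde S$ is the reduced preimage of $S$, then
$K_{\widetilde Y}+\widetilde S$ is the pullback of the log divisor
above. So it is plt, and both it and $\widetilde S$ are anti-ample over
$\widetilde V$. The components of $\widetilde S$ are disjoint, and so are
their images, the fibres being connected. We shrink $\widetilde V$ to make
it affine and $\widetilde S$ irreducible. Let $Z\subset\widetilde V$ be the
image of $\widetilde S$.

Every branch in $\widetilde V_\reg$ is smoothable in $X$. Indeed,
$V\dashrightarrow Y$ is an open embedding outside codimension $2$. So a
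general translate of the branch gives a disc in $Y$ which meets the
exceptional locus of $\pi$ only at general points of components of
$\Theta'$, with contact $k$.

We shall find $e>0$ with the following property.
\begin{description}
\item{$(*)$} For each branch $\beta$ on $\widetilde Y$ having contact $e$
with $\widetilde S$ at a general point, there is a map
$\Gamma:\Spec\C[[s,t]]\to\widetilde V$ such that $\Gamma(0,t)$ is the
image of $\beta$, and all nonclosed points go to $\widetilde V_\reg$.
\end{description}
This is enough. By \cite{Ar}, $\Gamma$ can be approximated to any order
by a convergent map $\Gamma'$. By Nakayama's lemma, the pullback of the
ideal of the singular locus still contains a power of $(s,t)$. So the
discs $\Gamma'(s,\cdot)$, $s\ne0$, lie in $\widetilde V_\reg$, and $\beta$
is smoothable by Lemma~\ref{glue}(2) and (3). Hence $S$ is
$ee'$-removable, where $e'$ is the ramification index of
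$\widetilde Y\to Y'$ along $\widetilde S$.

{\em Step 3: a rational curve.}
Let
$$
\mathcal T=\Spec_{\widetilde Y}\bigoplus_{j\in\Z}\Oh(-j\widetilde S),
$$
where the $j$-th summand has weight $j$ for $\C^*$. The section
$1\in\Oh(\widetilde S)$ is a function $u$ of weight $-1$. Outside
$\mathcal T_0=\{u=0\}$, the space $\mathcal T$ is
$(\widetilde V\setminus Z)\times\C^*$. A general fibre of
$\widetilde S\to Z$ is a Koll\'ar component over a transversal slice to
$Z$. The corresponding fibre of $\mathcal T_0\to Z$ is $C\setminus o$,
where $C$ is the orbifold cone over this component and $o$ is its vertex.
The cone $C$ is klt \cite[Section~2.4]{LX} (see also \cite{Ko04}), of
dimension $\codim Z\ge2$.

Let $\C^*$ act on $\C^2$ with weights $1$, and put
$F=((C\times\C^2)\setminus(o,0))/\C^*$. The action is free outside
$C\times0$, which has codimension $2$. So $F$ is a klt Fano variety. By
(FRC) it has a free rational curve in $F_\reg$. A general deformation of
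this curve avoids the images of $C\times0$ and $o\times\C^2$
\cite[II.3.7]{Ko96}. Pull back the $\C^*$-torsor to the curve and project
to $C$. We obtain
$$
\varphi:\C^2\setminus0\to(C\setminus o)_\reg\subseteq(\mathcal T_0)_\reg,
\qquad\varphi(\lambda w)=\lambda^e\cdot\varphi(w),
$$
for some $e>0$. The equivariant bundles $\varphi^*T_C$ and
$\varphi^*T_{\mathcal T_0}$ descend to bundles $\mathcal N$ and
$\mathcal M$ on $\mathbb P^1$. By the Euler sequence,
$\mathcal N\oplus\Oh(e)^2$ is an extension of the pullback of $T_F$ by
$\Oh$. Also $\mathcal M/\mathcal N$ is trivial. Hence $\mathcal M$ is
nef.

Equivariant maps such as $\varphi$ are sections of a bundle over
$\mathbb P^1$ with fibre $(\mathcal T_0)_\reg$, and $\mathcal M$ is the
normal bundle of the section. Thus $\varphi$ can be deformed, keeping
$\mathcal M$ nef, so that $\varphi(0,1)$ is any point of a dense open
subset of $\mathcal T_0$. Using the action we can take this subset to be
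invariant, that is, to contain all points over a general point of
$\widetilde S$.

{\em Step 4: proof of $(*)$.}
Lift $\beta$ to a branch $\widetilde\beta$ in $\mathcal T$ with
$u\widetilde\beta(t)=t^e$, and choose $\varphi$ with
$\varphi(0,1)=\widetilde\beta(0)$. Let $\sigma$ be a variable of weight
$-1$. We extend $\varphi$, order by order in $\sigma$, to an equivariant
formal map $\Psi(w,\sigma)$ into $\mathcal T$ with
$$
u\Psi=\sigma^e,\qquad\Psi((0,1),\sigma)=\widetilde\beta(\sigma).
$$
The morphism $u$ is smooth along the image of $\varphi$. So the
extensions from order $j-1$ to order $j$ which satisfy the first
equation form a torsor under $\mathcal M(j)$ on $\mathbb P^1$. An extension
exists because $H^1(\mathcal M(j))=0$. It can be corrected to satisfy
the second equation because $\mathcal M(j)$ is globally generated.

Functions on $\widetilde V$ are invariant, so they pull back to power
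series in $(s,t)=\sigma w$. This defines $\Gamma$. On $\mathcal T_\reg$,
the pullback of the ideal of the singular locus of $\widetilde V$
contains a power of $u$. Therefore, on the blow-up of $\Spec\C[[s,t]]$ at
the closed point, this ideal vanishes only on the exceptional curve
$\{\sigma=0\}$. This is $(*)$.
\end{proof}

\begin{duality}
Let $X$ be a klt variety, and $v$ a valuation with $a(v)\notin\Z$ whose
center has codimension $m$. Then there are valuations $v_1$ and $v_2$
such that
$$
a(v_1)\equiv a(v),\qquad a(v_2)\equiv-a(v),\qquad a(v_1)+a(v_2)\le m.
$$
\end{duality}

The two valuations come from the two branches of a node, into which an
annulus in $X_\reg$ degenerates.

\begin{proof}
{\em Step 1: it is enough to obtain the bound $n$.}
Assume (LOC), and cut $X$ by $n-m$ general hyperplanes. The section $X'$
is klt of dimension $m$. Its preimage $Y'\subset Y$ is a log resolution
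which meets $P$. By adjunction, the components of $D_j\cap Y'$ have log
discrepancy $a(D_j)$. The statement with the bound $\dim X'$ gives two
valuations over $X'$. Replace each of them by a monomial valuation on $Y$
with the same values on the $D_j$. By (\ref{retr}) this lowers the log
discrepancy by a nonnegative integer.

{\em Step 2: annuli.}
Take $k$ as in Smoothing, and consider the curves
$$
C_\sigma=\{t_1t_2=\sigma^k,\ |t_1|\le\varepsilon,\ |t_2|\le\varepsilon\}.
$$
For small $\sigma\ne0$ this is an annulus, and $C_0$ is a pair of discs
joined at a node. Near the boundary circle $|t_i|=\varepsilon$ we use
$t_i$ as a coordinate. A map from $C_0$ to $X$ will mean a pair of maps
from the two discs. The polynomial
$$
\eta=t_1+\sum_{i=1}^k\binom ki\sigma^{k-i}t_2^{i-1}
$$
satisfies $t_2\eta=(t_2+\sigma)^k$ on $C_\sigma$, and equals
$t_1+t_2^{k-1}$ on $C_0$. Choose coordinates on $Y$ at a general point of
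$P$, the first being an equation of $P$, and put
$\Gamma=\pi(\eta^q,0,\dots,0)$. For $\sigma\ne0$, the function
$\delta\Gamma$ has a single zero on $C_\sigma$. Its multiplicity is
$d^*=kv(\delta)$, and the contact with $P$ there is $qk$. So this branch
is smoothable.

Fix $N\ge\alpha d^*$. Let $\mathcal P$ be the space of maps
$$
g=c_0+\sum_{i=1}^N(c_it_1^i+c_i't_2^i),\qquad c_i,c_i'\in\C^n,
$$
so that $\dim\mathcal P=n(2N+1)$. For $\tau=(\sigma,g)$, let
$z_\tau=p\Gamma+g:C_\sigma\to\C^n$. Consider the triples consisting of a
radius $\varepsilon$, a parameter $\tau_0=(0,g_0)$, and a lift $\gamma$ of
$z_{\tau_0}$ to $X$, with branches $\gamma_1,\gamma_2$ at the node, such
that:
\begin{description}
\item{\rm (LIM)} $\delta\gamma$ vanishes only at the node;
$a(\gamma_1)\equiv a(v)$; and there are $\tau_\nu\to\tau_0$ with
$\sigma_\nu\ne0$, and lifts of $z_{\tau_\nu}$ which have only ordinary
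zeros and converge to $\gamma$ near the two boundary circles.
\end{description}
The restriction of $\Gamma$ to $C_0$ gives such a triple, by
Lemma~\ref{glue}(1) applied to each annulus with the coordinate $t_1$.
Choose a triple for which
$d=\ord\delta\gamma_1+\ord\delta\gamma_2$ is {\em minimal\/}. Then
$d\le d^*$. Put $R=\rho(\gamma_1)+\rho(\gamma_2)$.

{\em Step 3: a lower bound for the number of parameters.}
Let $\tau$ range over a small ball $U\subset\C\times\mathcal P$ around
$\tau_0$. Near the boundary circles, $z_\tau$ has a unique lift close to
$\gamma$. We call it the boundary lift; it is holomorphic in $\tau$. By
the argument principle, $\delta z_\tau$ has $d$ zeros for $\sigma\ne0$.
For the same reason, on any extension of the boundary lift to $C_\sigma$,
the values of $\rho$ at the zeros add up to $R$. The zeros for
$\tau_\nu$ are ordinary, so exactly $l=d-R$ of them are distinct. In
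particular, $R\in\Z$.

The monic polynomial whose roots are the $t_1$-coordinates of the zeros
has bounded holomorphic coefficients. Hence it defines a holomorphic map
$U\to\C^d$. The polynomials with at most $l$ distinct roots form a
subvariety of $\C^d$ of pure codimension $R$. So every component of its
preimage has codimension $\le R$ in $U$. Let $G$ be a component
containing infinitely many $\tau_\nu$, and hence $\tau_0$. Let
$G^\circ\subset G$ be the subset where $\sigma\ne0$ and there are exactly
$l$ distinct zeros. It is the complement of a proper analytic subset, so
it is dense and connected.

Over $G^\circ$, the annuli with the zeros removed form a topologically
locally trivial family, and $p$ induces an unramified covering of it.
Whether the boundary lift extends to a section of this covering is
therefore independent of $\tau\in G^\circ$. It does extend for $\tau_\nu$.
The section is bounded, so it extends over the zeros to a lift
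$\gamma_\tau$. The orders of $\delta$ and $h$ at the zeros are locally
constant on $G^\circ$, so the zeros stay ordinary. By Montel's theorem,
the boundary lift extends to a lift $\gamma_\tau$ for all $\tau\in G$.
Away from the node, $\gamma_\tau$ is continuous in $\tau$.

Let $G_0$ be a component of $G\cap\{\sigma=0\}$ through $\tau_0$. It is a
divisor in $G$, and so
\begin{equation}\label{low}
\dim G_0\ge n(2N+1)-R.
\end{equation}

{\em Step 4: an upper bound.}
Let $\tau\in G_0$. A zero of $\delta\gamma_\tau$ other than the node is a
limit of a cluster of ordinary zeros, so its $\rho$ is an integer. The
sum of the values of $\rho$ on the first disc is $\rho(\gamma_1)$, by the
argument principle. Hence the first branch of $\gamma_\tau$ at the node
again has $a\equiv a(v)$. Thus $\gamma_\tau$ satisfies (LIM) with a
smaller radius. By the minimality of $d$, the function
$\delta\gamma_\tau$ has no zeros other than the node. In particular, the
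branches $\gamma_{\tau,1},\gamma_{\tau,2}$ have
$\rho(\gamma_{\tau,i})=\rho(\gamma_i)$.

By Cauchy's formula the $\gamma_{\tau,i}$ are holomorphic in $\tau$ on the
nonsingular locus of $G_0$. Take $\tau$ as in Lemma~\ref{tan} for both
branches, and put $b_i=a(\gamma_{\tau,i})$. A tangent vector to $G_0$ at
$\tau$ is determined by its restrictions to the two discs. These are
polynomial maps of degree $\le N$ lying in $L(\gamma_{\tau,1})$ and
$L(\gamma_{\tau,2})$. By (\ref{col}), $L(\gamma_{\tau,i})$ has colength
$b_i+\rho(\gamma_i)\le N$, so it imposes this many independent
conditions. Therefore
$$
\dim G_0\le 2n(N+1)-b_1-b_2-R.
$$
Together with (\ref{low}) this gives $b_1+b_2\le n$. Finally,
$b_1\equiv a(v)$ and $b_1+b_2\equiv-R\equiv0$. Neither $b_i$ is $0$, so
both are log discrepancies of valuations.
\end{proof}

\begin{warning}
We do not assert that $v_1$ and $v_2$ have the same center as $v$.
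\end{warning}

\begin{example}
Let $X$ be a terminal $3$-fold, and let $a(v)$ have denominator $r>1$. Two
fractional log discrepancies with an integral sum $\le3$ are then of the form
$1+j/r$ and $2-j/r$. Duality for the multiples of $v$ gives all the
discrepancies $1/r,\dots,(r-1)/r$. This recovers the theorem of Kawamata
\cite{Ka} without the classification of terminal points.

In any dimension, if a valuation centered at an isolated klt singularity
has fractional log discrepancy, then the m.l.d. at this point is
$\le n/2$. Compare Borisov's toric bound quoted in \cite{Sh02}.
\end{example}

\begin{corollary}\label{count}
Suppose that $a(v)$ has denominator $r$, and that the center of $v$ has
codimension $\le m$. For $0<\varepsilon<1$, at least
$\varepsilon r/2-1$ different numbers $\le(m-1)/2+\varepsilon$ are log
discrepancies of valuations over $X$.
\end{corollary}

\begin{proof}
Put $\mu=(m-1)/2$. The interval $(\mu,\mu+\varepsilon]$ contains at least
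$\varepsilon r-2$ numbers $\theta\in\frac1r\Z\setminus\Z$. For each of
them apply Duality to a multiple of $v$ with log discrepancy
$\equiv\theta$. Either $a(v_1)\le\theta$, or $a(v_1)\ge\theta+1$ and
$a(v_2)\le m-1-\theta<\mu$. So one of the classes $\pm\theta$ contains a
log discrepancy $\le\mu+\varepsilon$. Each such number arises from at most
two values of $\theta$.
\end{proof}

\begin{example}\label{sharp}
For odd $n$, take the quotient singularity
$\frac1r(1,-1,\dots,1,-1,1)$. The least log discrepancy $\equiv j/r$ is
$(n-1)/2+j/r$, for $0<j<r$. So Duality is sharp, and the number $(m-1)/2$ in
Corollary~\ref{count} cannot be lowered for odd $m$.
\end{example}

We also need semicontinuity within one residue class. Without the
congruence, the following is Ambro's conjecture \cite{Am}, proved for all
log pairs in the preprint \cite{La}. Our proof is independent of
\cite{La}.

\begin{specialization}
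Let $v$ be a valuation with center $V$ on a klt variety $X$, and let
$x\in V$ be a closed point. Then there is a valuation $w$ with center $x$
such that $a(w)\equiv a(v)$ and $a(w)\le a(v)+\dim V$.

Consequently, $a^0(x)\le n$, and $\{x\mid a^\theta(x)\le c\}$ is closed
for all $\theta$ and $c$.
\end{specialization}

\begin{proof}
We argue as for Duality, with the disc $|t|\le\varepsilon$ in place of
$C_\sigma$. Assume (LOC). Choose coordinates adapted to $D$ at a point of
$P$ over $x$, the first being an equation of $P$, and put
$$
\Gamma(\sigma,t)=\pi\bigl(t^q,(t-\sigma)^k,\dots,(t-\sigma)^k\bigr).
$$
Let $d^*$ be the order of $\delta\Gamma(0,t)$, and put $d_0=v(\delta)$,
$\rho_0=v(h)/r$ and $m=\alpha d^*+1$. Let $\mathcal P$ be the space of
polynomial maps of degree $\le d^*+m$, and $z_\tau=p\Gamma+g$ for
$\tau=(\sigma,g)$.

Consider the branches $\beta$ having contact $q$ with $P$ and $0$ with
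the other $D_j$. Let $\mathcal J\subseteq(\C[t]/t^m)^n$ be the Zariski
closure of the set of jets of the $p\beta$. The jets of these branches on
$Y$ form an irreducible nonsingular variety, and the differential of its
map to $\mathcal J$ has image $L(\beta)$ modulo $t^m$. So $\mathcal J$ is
irreducible, of codimension $\le a(v)+\rho_0$ by (\ref{col}).

Call a lift of $z_\tau$ {\em marked\/} if the jet of $z_\tau$ at $0$ is in
$\mathcal J$, the branch at $0$ has $\ord\delta=d_0$ and $\rho=\rho_0$,
and the other zeros are ordinary. Consider the triples
$(\varepsilon,\tau_0,\gamma)$ where $\gamma$ is a lift of $z_{\tau_0}$,
$\gamma(0)=x$, the function $\delta\gamma$ vanishes only at $0$, and
$\gamma$ is a limit of marked lifts with $\tau_\nu\to\tau_0$. By Smoothing
and Lemma~\ref{glue}(1), $\Gamma(0,t)$ gives such a triple. Choose one with
minimal $d=\ord\delta\gamma$, and put $R=\rho(\gamma)$. If the marked
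lifts have $l$ distinct zeros other than $0$, then
$R-\rho_0=d-d_0-l$.

In a small ball $U$ around $\tau_0$, require the jet of $z_\tau$ to lie in
$\mathcal J$. Then $t^{d_0}$ divides $\delta z_\tau$. Require further that
the quotient have at most $l$ distinct zeros. Let $G$ be a component of
this locus containing infinitely many $\tau_\nu$. Its codimension is at
most
$$
(a(v)+\rho_0)+(d-d_0-l)=a(v)+R.
$$
Let $G^\circ$ be the subset where the quotient has exactly $l$ distinct
zeros, none of them at $0$. As in Step~3 above, there are lifts
$\gamma_\tau$, continuous in $\tau\in G$ and marked for $\tau\in G^\circ$.

On $G$ we have $z_\tau(0)\in p(V)$. So the fibre over $p(x)$ has a component
$G_0\ni\tau_0$ with
$$
\codim_UG_0\le a(v)+R+\dim V.
$$
For $\tau\in G_0$ we have $\gamma_\tau(0)=x$, since $p$ is finite. By the
minimality of $d$, the function $\delta\gamma_\tau$ vanishes only at $0$.
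Hence $\rho(\gamma_\tau)=R$. For general $\tau\in G_0$, Lemma~\ref{tan} and
(\ref{col}) give $\codim_UG_0\ge a(\gamma_\tau)+R$. Thus
$a(\gamma_\tau)\le a(v)+\dim V$, and
$a(\gamma_\tau)\equiv-R\equiv-\rho_0\equiv a(v)$. The branch $\gamma_\tau$
meets some $D_j\subseteq\pi^{-1}x$, so its monomial valuation $w$ has
center $x$.

Taking for $v$ a prime divisor of $X$ through $x$, we get $a^0(x)\le n$.
The set $\{a^\theta\le c\}$ is constructible by Lemma~\ref{std}(2). If it
is dense in $X$, then $\theta\equiv0$ and $c\ge n$, so it is $X$. If it
contains the general point of $V\ne X$, then $a^\theta(V)+\dim V\le c$,
so it contains $V$.
\end{proof}

Now let $X_0\dashrightarrow X_1\dashrightarrow\cdots$ be a sequence of
flips of klt varieties. Let $E_i\subset X_i$ and $E_i^+\subset X_{i+1}$ be
the exceptional loci, and let $a_i$ be the m.l.d. in $E_i$. By
Specialization, $a_i\le n$. The count of cycles in the next proof is that of
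\cite{Sh04}, made in one residue class at a time. For related reductions to
finitely many valuations see \cite{HL}.

\begin{lemma}\label{fin}
Suppose that $a_i>c-1$ for all $i$. Then only finitely many valuations
with $a(X_0,v)\le c$ are ever moved. In particular, the number of values
$\le c$ taken by $a(X_i,\cdot)$ is bounded independently of $i$.
\end{lemma}

\begin{proof}
The function $a(X_0,\cdot)$ takes finitely many values $\le c$. Let $b$ be
one of them, and suppose by induction that only finitely many valuations
with $a(X_0,v)<b$ are ever moved. By Monotonicity, each of these is
raised to the value $b$ by at most one flip. Also, all valuations centered
in $E_i^+$ have log discrepancy $>a_i>b-1$. So, for $i\gg0$,
\begin{equation}\label{none}
a^b(V)>b\quad\text{for every irreducible closed }V\subseteq E_i^+.
\end{equation}

Fix $d\in\{0,\dots,n-2\}$, and put
$$
W_i=\{x\in X_i\mid a^b(x)\le b+d\}.
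$$
This set is projective, by Specialization. Let $N_i$ be the dimension of
the subspace of $H_{2d}(W_i,\Q)$ spanned by algebraic cycles. The sets
$W_i\setminus E_i$ and $W_{i+1}\setminus E_i^+$ are the same set $U$. The
algebraic classes of both $W_i$ and $W_{i+1}$ map onto those in the
Borel--Moore homology of $U$. By (\ref{none}) and Lemma~\ref{std}(2),
$\dim(W_{i+1}\cap E_i^+)<d$. So the second map is injective, and
$N_i\ge N_{i+1}$ for $i\gg0$.

Suppose that the $i$-th flip moves a valuation with $a(X_i,v)=b$ and with
center $V$ of dimension $d$. Then $V\subseteq W_i\cap E_i$. Its class is
nonzero by projectivity, and restricts to $0$ on $U$. Hence
$N_i>N_{i+1}$.

Letting $d$ vary, we see that only finitely many flips move a valuation
with $a(X_i,v)=b$. Each of them moves finitely many such valuations, by
Lemma~\ref{std}(1), since $b<a_i+1$. A valuation with $a(X_0,v)=b$ still has
this log discrepancy when it is first moved. This completes the induction.

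Finally, a value $\le c$ of $a(X_i,\cdot)$ is either a value of
$a(X_0,\cdot)$ or is taken at one of the finitely many valuations just
found.
\end{proof}

\begin{theorem}
There is no infinite sequence of flips of $n$-dimensional klt varieties
with $a_i\ge(n-3)/2$ for all $i$.

More precisely, for an infinite sequence put $a=\liminf a_i$. Then:
\begin{enumerate}
\item there is a valuation $v$ such that the numbers $a(X_i,v)$ are less
than $a$, tend to $a$, and equal $a_i$ for infinitely many $i$;
\item for each integer $m<2a+3$ there is an integer $r>0$ such that every
$rK_{X_i}$ is Cartier outside a closed subset of codimension $>m$; and
\item $a\le(n-3)/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
For any $c<a+1$, Lemma~\ref{fin} applies after we drop finitely many
flips.

(1) Take $c=a+1/2$ and a subsequence on which $a_i\to a$. The valuations
which compute these $a_i$ eventually belong to the finite set of
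Lemma~\ref{fin}. One of them occurs infinitely often. By Monotonicity it has
the required properties.

(2) Choose $0<\varepsilon<1$ with $c=(m-1)/2+\varepsilon<a+1$. By
Lemma~\ref{fin} and Corollary~\ref{count}, there is a common denominator
$r$ for the numbers $a(X_i,w)$, for all $i$ and all $w$ whose center on
$X_i$ has codimension $\le m$. Let $\pi:Y\to X_i$ be a resolution. Outside a
closed subset of $X_i$ of codimension $>m$, the divisor $\pi^*(rK_{X_i})$ is
integral. Over a small contractible neighbourhood of a point there, it
defines a torsion line bundle. The preimage of this neighbourhood is simply
connected, because resolutions of klt singularities preserve the
fundamental group \cite[Theorem~1.1]{Ta}. So the line bundle is trivial,
and $rK_{X_i}$ is Cartier.

(3) Otherwise (2) holds with $m=n$. Then all $a(X_i,v)\in\frac1r\Z$, which
contradicts (1).

By (1) and (3), $a_i<(n-3)/2$ for infinitely many $i$.
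\end{proof}

\begin{corollary}\label{seven}
Every sequence of flips starting from a projective klt variety $X$ terminates if
all exceptional divisors over $X$ have log discrepancy $\ge(n-3)/2$. In
particular, this holds when:
\begin{itemize}
\item $n\le7$, and $X$ is nonsingular or Gorenstein terminal;
\item $n\le6$, $X$ is terminal, and $2K_X$ is Cartier; or
\item $n\le5$, and $X$ is canonical.
\end{itemize}
\end{corollary}

\begin{proof}
Flips are small, so a divisor centered in $E_i$ is exceptional over $X$.
Apply Monotonicity and the theorem. In the three cases the exceptional log
discrepancies are at least $2$, $3/2$ and $1$.
\end{proof}

\begin{corollary}
Let $X$ be a nonsingular projective variety of dimension $\le7$. Every MMP
of $X$ whose divisorial contractions have discrepancy $\ge1$ terminates. If
$K_X$ lies in the closed movable cone, then every MMP of $X$ terminates.
\end{corollary}

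\begin{proof}
There are finitely many divisorial contractions. After the last one, all
exceptional log discrepancies are still $\ge2$, and Corollary~\ref{seven}
applies. If $K_X$ lies in the closed movable cone, then so does the
canonical class after each flip, and no divisor is contracted (cf.
\cite[Corollary~4.1]{Ji} for $n\le6$).
\end{proof}

\begin{corollary}\label{index}
In any dimension, along a sequence of flips starting from a canonical
variety, the Cartier index of $K$ is bounded in codimension $5$. If the
sequence starts from a nonsingular variety, it is bounded in codimension
$7$.
\end{corollary}

\begin{proof}
We can assume that the sequence is infinite. Since $a_i\ge1$
(respectively, $\ge2$), part (1) of the theorem gives $a>1$ (respectively,
$a>2$). Apply part (2).
\end{proof}

\begin{corollary}\label{six}
For an infinite sequence of flips of terminal $6$-folds, there is a
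valuation whose log discrepancies increase to a limit $\le3/2$ without
reaching it, and whose center on $X_i$ is a closed point for all $i\gg0$.
\end{corollary}

\begin{proof}
Take $v$ from part (1) of the theorem, and use part (3). The denominators of
$a(X_i,v)$ tend to infinity. By Corollary~\ref{index}, the center eventually
has codimension $6$.
\end{proof}

\begin{remark}
The number $(n-3)/2$ is where the two estimates meet. A large index
produces many log discrepancies near or below $(n-1)/2$, and by
Example~\ref{sharp} it need not produce smaller fractional ones. The flips are
controlled only below $a+1$: a flip which moves a divisor also moves the
blow-ups of all general hypersurfaces in it, whose log discrepancies are
larger by $1$.
\end{remark}

\begin{question}
Can the valuation in Corollary~\ref{six} be excluded? This would give
termination of every MMP of a nonsingular $6$-fold.
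\end{question}

\begin{question}
Is the denominator of the m.l.d. $a$ of a klt point bounded in terms of $n$
and of the number of valuations centered at the point with log discrepancy
$<a+1/2$?
\end{question}

\subsection*{List of notation and terminology}

\noindent
$a(v)=a(X,v)$, the log discrepancy of a valuation $v=q\ord_P$

\medskip\noindent
$a^\theta(V)$, the least $a(v)\equiv\theta$ for $v$ with center $V$

\medskip\noindent
$a_i$, the m.l.d. in the exceptional locus $E_i$ of the $i$-th flipping
contraction

\medskip\noindent
$a(\gamma)$, $\rho(\gamma)$, $L(\gamma)$, the invariants of a branch,
related by (\ref{col})

\medskip\noindent
$E_i^+$, the exceptional locus of the $i$-th flipped contraction

\medskip\noindent
(FRC), Xu's theorem on free rational curves

\medskip\noindent
(LIM), the condition on nodal curves in the proof of Duality

\medskip\noindent
(LOC), the local data $p,\delta,\pi,D,\omega$; they determine $h$ and
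$\alpha$

\medskip\noindent
moved valuation, one whose center lies in the exceptional locus of a flip

\medskip\noindent
ordinary zero, a zero of $\delta\gamma$ with $\rho=\ord\delta\gamma-1$

\medskip\noindent
smoothable branch, a limit of discs in $X_\reg$

\medskip\noindent
$\equiv$, congruence modulo $\Z$

\end{document}
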